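\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm0}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem0}{Remark}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\title[Oh's volume conjecture for symmetric deformations]
{Oh's volume conjecture for sign-symmetric deformations of Clifford tori in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh conjectured that the Clifford torus in $\C P^n$ and the product tori in $\C^n$ have least volume in their Hamiltonian isotopy classes. We prove both statements, in every dimension and with uniqueness of the minimizer, for deformations which commute with the sign changes of the coordinates. The deformations may be arbitrarily large. The result holds for all Lagrangian torus orbits, including those which are known not to be minimizing when no symmetry is imposed. It follows from a sharp weighted isoperimetric inequality for Lagrangian submanifolds of $(\C^\ast)^n$. The proof combines spectral invariants with a Crofton formula for products of geodesics of Zoll surfaces.
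\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Oh90}, \cite{Oh93} Oh posed the problem of minimizing the volume of a Lagrangian submanifold of a K\"ahler manifold within its Hamiltonian isotopy class. The infinitesimal form of the problem, Hamiltonian stability, is a question about a spectrum, and it has been answered for many homogeneous examples. Oh treated the standard tori, and Ono \cite{Ono} showed that all Lagrangian torus orbits in $\C P^n$ are Hamiltonian stable. Ma and Ohnita \cite{MO} decided the question for the Gauss images of all homogeneous isoparametric hypersurfaces. Such results single out the candidates for minimizers, but they say nothing about large deformations.

The global problem is much less understood. Kleiner and Oh proved that $\R P^n\subset\C P^n$ is a minimizer by combining a Crofton formula with a lower bound for Lagrangian intersections (\cite{Oh90}). The same scheme works for the product of equators in $S^2\times S^2$ (Iriyeh--Ono--Sakai \cite{IOS}) and for the totally geodesic Lagrangian sphere in the complex hyperquadric (Iriyeh--Sakai--Tasaki \cite{IST}). These examples are all totally geodesic. The basic examples which are not totally geodesic are the product tori
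\[
T(R)=\{z\in\C^n\mid |z_j|=R_j\ (j=1,\dots,n)\}
\]
and the Clifford torus $\{|z_0|=\dots=|z_n|\}\subset\C P^n$. Oh conjectured that they are minimizers.

For these tori Viterbo \cite{Vi00} and Goldstein \cite{Go} obtained lower bounds in all dimensions, with constants which are not sharp. Sharp results in dimension two are due to Anciaux \cite{An} for Hamiltonian minimal competitors, and to Evans--Lotay--Schulze \cite{ELS} for deformations inside the three-sphere. The recent theorems of Lee--Yeon \cite{LY} and Luo--Ma--Yin \cite{LMY} reduce the conjecture for the Clifford tori in $\C^2$ and $\C P^2$ to the existence of a smooth minimizer. For $n\geq 3$ there are counterexamples among the other torus orbits. Using Chekanov's classification \cite{Ch}, Viterbo \cite{Vi00} and Iriyeh--Ono \cite{IO} showed that most torus orbits in $\C^n$ and $\C P^n$ are not minimizers. We know of no earlier sharp lower bound for large deformations of these tori when $n\geq3$, except where a continuous symmetry lowers the dimension.

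In this paper we prove the conjecture in all dimensions under a finite symmetry. The group $\{\pm1\}^n$ acts on $\C^n$, and $\{\pm1\}^{n+1}$ acts on $\C P^n$, by changing the signs of the coordinates. Our main result is the following (see Theorems \ref{thm:Cn} and \ref{thm:CPn}).

\begin{thm0}
Let $n\geq1$, and let $T$ be a product torus in $\C^n$ or a Lagrangian orbit of the diagonal torus in $\C P^n$, for instance the Clifford torus. If a Hamiltonian isotopy $\{\phi_t\}$ commutes with the sign changes, then
\[
\Vol(\phi_1(T))\geq\Vol(T),
\]
and equality holds only if $\phi_1(T)=T$.
\end{thm0}

In particular, none of the volume decreasing deformations of \cite{Vi00}, \cite{IO} can be made sign-symmetric. The theorem is a special case of an isoperimetric inequality in which no isotopy appears. Write $\theta_j=\arg z_j$.

\begin{thm0}
Let $L\subset(\C^\ast)^n$ be a compact connected embedded Lagrangian submanifold which is invariant under the sign changes. Suppose that $\sum_j(|z_j|^2-R_j^2)\,d\theta_j$ is exact on $L$, where $R_j>0$. Then for every $c\in\R^n$,
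\[
\int_L\exp\Bigl(\sum_{j=1}^nc_j(|z_j|^2-R_j^2)\Bigr)\,dv\ \geq\ \prod_{j=1}^n2\pi R_j,
\]
and equality holds only if $L=T(R)$.
\end{thm0}

The exactness assumption is automatic, for suitable $R$, when $L$ is a torus and $\theta:L\to T^n$ has nonzero degree. We also show that every Lagrangian orbit of a compact toric K\"ahler manifold is a global minimizer among deformations with sufficiently large finite symmetry (Theorem \ref{thm:toric}). We do not prove the conjecture for the Clifford tori without symmetry; the remark after Theorem \ref{thm:Cn} shows where the argument stops.

The proof follows the scheme of Kleiner and Oh, but it does not use the ambient isometry group. We intersect $L$ with products of closed curves. These curves are the geodesics of a Zoll surface of revolution (cf.\ \cite[Chapter 4]{Be}), chosen so that all of them enclose the same symplectic area. The resulting Crofton formula bounds a Gaussian volume of $L$, not the volume itself. To remove the Gaussian weight we use the actions of the intersection points, and not only their number. Rotating the curves and differentiating the spectral invariants, we find that the essential intersection points have the same average moment as $T$. This allows an arbitrary exponential weight.

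The paper is organized as follows. In Section \ref{sec:exact} we recall the spectral invariants and prove the weighted intersection estimate. Section \ref{sec:zoll} describes the Zoll surfaces and their Crofton formula. In Section \ref{sec:method} we combine the two into a volume estimate in $T^\ast T^n$. Sections \ref{sec:Cn}, \ref{sec:CPn} and \ref{sec:toric} apply it to $\C^n$, to $\C P^n$ and to compact toric K\"ahler manifolds.

\section{Hamiltonian deformations and exact Lagrangian submanifolds}
\label{sec:exact}

Throughout, Lagrangian submanifolds are smooth, compact, connected, embedded and without boundary. We put $T^n=\R^n/2\pi\Z^n$.

\subsection{Equivariant deformations of torus orbits}

Let $M$ be $\C^n$ or a compact toric K\"ahler manifold of complex dimension $n$, and let $M^\circ$ be the open set on which $T^n$ acts freely. On $M^\circ$ there are angle and action coordinates $(\theta,x)$ with $\omega=\sum dx_j\wedge d\theta_j$. The Lagrangian orbits are the tori $T_a=\{x=a\}$.

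\begin{defn}
A Lagrangian submanifold $L\subset M^\circ$ is called \emph{$a$-exact} if the $1$-form $\sum_j(x_j-a_j)\,d\theta_j$ is exact on $L$.
\end{defn}

\begin{lem}\label{lem:equiv}
Let $\Gamma\subset T^n$ be a finite subgroup such that each point of $M\setminus M^\circ$ is fixed by a nontrivial element of $\Gamma$. If a Hamiltonian isotopy $\{\phi_t\}$ commutes with $\Gamma$, then $\phi_t(T_a)$ is contained in $M^\circ$, is $\Gamma$-invariant and is $a$-exact.
\end{lem}

\begin{proof}
By assumption $M^\circ$ is the set on which $\Gamma$ acts freely, so each $\phi_t$ preserves it. The form $\sum(x_j-a_j)d\theta_j$ is a primitive of $\omega$ on $M^\circ$ which vanishes on $T_a$. Its periods do not change under a Hamiltonian isotopy of $M^\circ$.
\end{proof}

Suppose that $\Gamma=\Z_{k_1}\times\dots\times\Z_{k_n}$, where $\Z_{k_j}$ acts by rotations of $\theta_j$. The functions
\begin{equation}\label{eq:quot}
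\varphi_j=k_j\theta_j,\qquad y_j=\frac{x_j-a_j}{k_j}
\end{equation}
identify $M^\circ/\Gamma$ symplectically with an open subset of $T^\ast T^n=T^n\times\R^n$, whose Liouville form is $\sum y_jd\varphi_j$. If $L$ is $\Gamma$-invariant and $a$-exact, then $\bar L=L/\Gamma$ is an exact Lagrangian submanifold of $T^\ast T^n$, because a primitive can be averaged over $\Gamma$. In the situation of Lemma \ref{lem:equiv}, $\bar L$ is moreover Hamiltonian isotopic to the zero section.

\subsection{Spectral invariants}

Let $L\subset T^\ast T^n$ be an exact Lagrangian submanifold, and choose $f:L\to\R$ with $df=\sum y_jd\varphi_j|_L$. For $F\in C^\infty(T^n)$ denote the graph of $dF$ by $K_F$. The \emph{action} of a point $z\in L\cap K_F$ is
\[
{\mathcal A}_F(z)=f(z)-F(\varphi(z)).
\]
The following known fact is all that we use from symplectic topology.

\begin{pro}\label{pro:spec}
There are functions $\ell_1,\dots,\ell_{2^n}:C^\infty(T^n)\to\R$ with the following properties.
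\begin{enumerate}
\item[(a)] $|\ell_m(F)-\ell_m(F')|\leq\max|F-F'|$.
\item[(b)] If $K_F$ is transverse to $L$, then there are pairwise distinct points $z_1,\dots,z_{2^n}\in L\cap K_F$ with ${\mathcal A}_F(z_m)=\ell_m(F)$.
\end{enumerate}
\end{pro}

We recall the construction. Suppose first that $L$ is Hamiltonian isotopic to the zero section, which suffices for all our statements about isotopies. By Sikorav \cite{Si}, $L$ has a generating function $S:T^n\times\R^N\to\R$ which is quadratic at infinity. After adding a constant to $S$, the critical points of $S-F$ correspond to the points of $L\cap K_F$, and the critical values are their actions. Transverse intersection points give nondegenerate critical points. Let $E^t=\{S-F\leq t\}$. The space $H_\ast(E^{\infty},E^{-\infty};\Z_2)$ has dimension $2^n$. Following Viterbo \cite{Vi92}, let $\ell_m(F)$ be the infimum of those $t$ for which
\[
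H_\ast(E^{t},E^{-\infty};\Z_2)\longrightarrow H_\ast(E^{\infty},E^{-\infty};\Z_2)
\]
has rank at least $m$. Then (a) follows from the inclusions between sublevel sets. Property (b) holds because the rank increases across a level by at most the number of critical points on that level.

For a general exact $L$, the Floer homology $HF(L,K_F;\Z_2)$ has dimension $2^n$, by the theorems of Fukaya--Seidel--Smith \cite{FSS}, Abouzaid \cite{Ab} and Kragh \cite{Kr}. One defines $\ell_m$ in the same way from the action filtration of the Floer complex. Then (a) is the usual estimate for continuation maps (cf.\ \cite{Oh97}), which also extends $\ell_m$ to the nontransverse case.

\subsection{A weighted intersection estimate}

For $\tau\in T^n$ put $F_\tau(\varphi)=F(\varphi-\tau)$.

\begin{lem}\label{lem:count}
Suppose that $K_{F_\tau}$ is transverse to $L$ for almost every $\tau$. Then for every $b\in\R^n$,
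\[
\frac1{(2\pi)^n}\int_{T^n}\ \sum_{z\in L\cap K_{F_\tau}}e^{\langle b,y(z)\rangle}\,d\tau\ \geq\ 2^n.
\]
\end{lem}

\begin{proof}
The transverse values of $\tau$ form an open set of full measure. On a small ball $B$ in this set, the intersection points are smooth functions $z_1(\tau),\dots,z_N(\tau)$. Their actions are
\[
A_l(\tau)=f(z_l)-F(\varphi(z_l)-\tau).
\]
Since $df=\sum y_jd\varphi_j$ and $y(z_l)=\nabla F(\varphi(z_l)-\tau)$, the terms which contain the derivative of $z_l$ cancel, and
\begin{equation}\label{eq:grad}
\nabla A_l(\tau)=y(z_l(\tau)).
\end{equation}

By Proposition \ref{pro:spec}(a), $\ell_m(\tau):=\ell_m(F_\tau)$ is a Lipschitz function on $T^n$. Hence $\nabla\ell_m=\nabla A_l$ almost everywhere on the set $\{\ell_m=A_l\}$. By Proposition \ref{pro:spec}(b) and \eqref{eq:grad}, for almost every $\tau\in B$ the vectors $\nabla\ell_1(\tau),\dots,\nabla\ell_{2^n}(\tau)$ are therefore the values of $y$ at $2^n$ distinct intersection points. Using $e^t\geq1+t$ we obtain
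\[
\sum_{z\in L\cap K_{F_\tau}}e^{\langle b,y(z)\rangle}\ \geq\ 2^n+\sum_{m=1}^{2^n}\langle b,\nabla\ell_m(\tau)\rangle
\]
for almost every $\tau\in T^n$. The last sum has integral zero over $T^n$.
\end{proof}

\section{Zoll surfaces with exact geodesics}
\label{sec:zoll}

\subsection{Description of the geodesics}

Put $J=(-\pi/2,\pi/2)$.

\begin{defn}
A \emph{profile} is a smooth function $Y:J\to\R$ with $Y(0)=0$ and $Y'>0$. Its \emph{weight} is the function
\[
w(r)=\frac{2\,Y(-r)}{Y(-r)-Y(r)},\qquad w(0)=1.
\]
\end{defn}

Writing $Y(r)=r\eta(r)$ with $\eta$ smooth and positive, we see that $w$ is smooth and positive, and that
\begin{equation}\label{eq:w}
w(r)+w(-r)=2,\qquad w(r)Y(r)+w(-r)Y(-r)=0.
\end{equation}
On the open subset $\{y\in Y(J)\}$ of $T^\ast S^1$ we use the coordinates $(\varphi,r)$, where $y=Y(r)$. Set
\begin{equation}\label{eq:zeta}
\zeta=\cos r\,d\varphi+\ii\,w(r)\,dr.
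\end{equation}
The first identity in \eqref{eq:w} is the classical condition for the metric $|\zeta|^2$ to be a Zoll metric. The second one will make its geodesics exact. We verify directly what we need.

For $s\in(0,\pi/2)$ and $u\in\R/2\pi\Z$ define $r,\alpha\in J$ by
\begin{equation}\label{eq:sphere}
(\cos r\cos\alpha,\ \cos r\sin\alpha,\ \sin r)=(\cos s,\ \sin s\cos u,\ \sin s\sin u).
\end{equation}
These are two systems of spherical coordinates on a hemisphere. Thus $(s,u)\mapsto(\alpha,r)$ is a diffeomorphism onto $J^2\setminus\{0\}$, and comparison of the area forms gives
\begin{equation}\label{eq:area}
\sin s\,ds\wedge du=\cos r\,d\alpha\wedge dr.
\end{equation}
For $\tau\in\R/2\pi\Z$ let $\gamma_{s,\tau}$ be the curve $u\mapsto(\varphi,Y(r))$, where $r$ is given by \eqref{eq:sphere} and
\begin{equation}\label{eq:phi}
\varphi=\tau+\Phi(s,u),\qquad \Phi(s,0)=0,\qquad
\frac{\partial\Phi}{\partial u}=\frac{w(r)\cos s}{\cos^2r}=\frac{w(r)\cos\alpha}{\cos r}.
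\end{equation}

\begin{lem}\label{lem:exactcurve}
There is a function $F_s\in C^\infty(S^1)$ such that $\gamma_{s,\tau}$ is the graph of the differential of $\varphi\mapsto F_s(\varphi-\tau)$.
\end{lem}

\begin{proof}
The substitution $u\mapsto u+\pi$ changes $r$ into $-r$. By \eqref{eq:w},
\[
\int_0^{2\pi}\frac{\partial\Phi}{\partial u}\,du=\int_0^{2\pi}\frac{\cos s\,du}{1-\sin^2s\sin^2u}=2\pi,
\qquad
\int_0^{2\pi}Y(r)\frac{\partial\Phi}{\partial u}\,du=0.
\]
Since $\partial\Phi/\partial u>0$, the first equation shows that $\gamma_{s,0}$ is the graph of a smooth $1$-form on $S^1$. The second shows that this form is exact.
\end{proof}

\begin{lem}\label{lem:liouville}
In the coordinates $(\varphi,r,\alpha)$ we have
\[
d(\cos s)\wedge d\tau=d\alpha\wedge\mathrm{Im}\bigl(e^{-\ii\alpha}\zeta\bigr)-\cos\alpha\sin r\,dr\wedge d\varphi.
\]
\end{lem}

\begin{proof}
The right hand side is the differential of
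\[
\cos\alpha\cos r\,d\varphi+w(r)\sin\alpha\,dr=\cos s\,d\varphi+w(r)\sin\alpha\,dr.
\]
By \eqref{eq:phi} this differential also equals
\[
d(\cos s)\wedge d\tau+\frac{w\cos\alpha}{\cos r}\bigl(-\sin s\,ds\wedge du+\cos r\,d\alpha\wedge dr\bigr),
\]
and the bracket vanishes by \eqref{eq:area}.
\end{proof}

\subsection{The Crofton formula}

Let $Y_1,\dots,Y_n$ be profiles. On the open set
\[
U=\{(\varphi,y)\in T^\ast T^n\mid y_j\in Y_j(J)\ (j=1,\dots,n)\}
\]
we have coordinates $(\varphi_j,r_j)$ and $1$-forms $\zeta_j$ as in \eqref{eq:zeta}. Consider the tori
\[
K_{s,\tau}=\gamma_{s_1,\tau_1}\times\dots\times\gamma_{s_n,\tau_n}\subset U,
\qquad (s,\tau)\in{\mathcal P}=(0,\pi/2)^n\times T^n,
\]
where the $j$-th factor is constructed from $Y_j$. We equip ${\mathcal P}$ with the probability measure
\[
d\nu=(2\pi)^{-n}\prod_{j=1}^n\sin s_j\,ds_j\,d\tau_j .
\]
For a real or complex $n$-form $\xi$, we write $|\xi|$ for the density which it induces on an $n$-dimensional submanifold.

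\begin{pro}\label{pro:crofton}
Let $L\subset T^\ast T^n$ be a compact submanifold of dimension $n$. Then almost every $K_{s,\tau}$ is transverse to $L$. For every continuous function $\psi\geq0$ on $L$,
\[
\int_{\mathcal P}\sum_{z\in L\cap K_{s,\tau}}\psi(z)\,d\nu
=\frac1{(2\pi)^n}\int_{L\cap U}\psi\int_{J^n}
\Bigl|\bigwedge_{j=1}^n\mathrm{Im}\bigl(e^{-\ii\alpha_j}\zeta_j\bigr)\Bigr|\,d\alpha .
\]
\end{pro}

\begin{proof}
By \eqref{eq:sphere} and \eqref{eq:phi}, the manifold of all triples $(s,\tau,u)$ is identified with an open subset of $U\times J^n$, namely the set where $(\alpha_j,r_j)\neq(0,0)$ for all $j$. The triples which correspond to points of $L$ form an open subset $Z$ of full measure in $(L\cap U)\times J^n$.

The projection $q:Z\to{\mathcal P}$ is a smooth map between manifolds of dimension $2n$. Its fiber over $(s,\tau)$ is $L\cap K_{s,\tau}$, and the kernel of $dq$ is isomorphic to $T_zL\cap T_zK_{s,\tau}$. The first assertion follows from Sard's theorem.

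To compute $q^\ast\nu$, take the wedge product of the $n$ identities given by Lemma \ref{lem:liouville}. A term which does not contain all the $d\alpha_j$ has degree greater than $n$ along $L$, and so it vanishes on $Z$. Therefore
\[
q^\ast\nu=(2\pi)^{-n}\Bigl|\bigwedge_j\mathrm{Im}\bigl(e^{-\ii\alpha_j}\zeta_j\bigr)\Bigr|\,d\alpha,
\]
and the second assertion is the area formula for $q$.
\end{proof}

\section{The method of volume estimates}
\label{sec:method}

\subsection{Two inequalities for Lagrangian subspaces}

For $n=2$ the first lemma is the estimate used by Iriyeh, Ono and Sakai \cite{IOS}. The proof below iterates the elementary case of a classical inequality for polynomials without zeros in the disc (cf.\ \cite{dB}).

\begin{lem}\label{lem:poly}
On every Lagrangian subspace $V$ of a tangent space of $U$,
\[
\int_{J^n}\Bigl|\bigwedge_{j=1}^n\mathrm{Im}\bigl(e^{-\ii\alpha_j}\zeta_j\bigr)\Bigr|\,d\alpha
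\ \leq\ 2^n\,|\zeta_1\wedge\dots\wedge\zeta_n| .
\]
\end{lem}

\begin{proof}
At the given point, $\omega=\sum\mu_j\,\mathrm{Im}\,\zeta_j\wedge\mathrm{Re}\,\zeta_j$ with $\mu_j>0$. Both sides of the inequality are homogeneous of degree one in each $\zeta_j$, so we may assume that all $\mu_j=1$. Choose a basis $v_1,\dots,v_n$ of $V$ which is orthonormal for $\sum|\zeta_j|^2$. Since $V$ is Lagrangian, the matrix $A=(\zeta_j(v_l))$ is unitary. On this basis the right hand side equals $2^n$, and the integrand equals
\[
2^{-n}\bigl|P(e^{2\ii\alpha_1},\dots,e^{2\ii\alpha_n})\bigr|,
\qquad
P(t)=\det\bigl(I-\diag(t_1,\dots,t_n)\bar AA^{-1}\bigr).
\]
It thus suffices to show that the mean of $|P|$ over the torus $\{|t_j|=1\}$ is at most $(4/\pi)^n$.

The polynomial $P$ has degree at most one in each variable, and $P(0)=1$. It has no zero in the open unit polydisc, because $\bar AA^{-1}$ is unitary. We prove the bound for all polynomials with these three properties, by induction on $n$. Write $P=P_0+t_nP_1$, where $P_0$ and $P_1$ depend on $t_1,\dots,t_{n-1}$. Then $P_0$ has the same three properties. Moreover $|P_1|\leq|P_0|$ on the open polydisc, since otherwise $P$ would vanish at $t_n=-P_0/P_1$. By continuity this holds on the closed polydisc.

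The mean of $|1+\xi t_n|$ over $|t_n|=1$ is a convex function of $\xi\in\C$, and it equals $4/\pi$ for $|\xi|=1$. Hence it is at most $4/\pi$ for $|\xi|\leq1$. It follows that the mean of $|P|$ in the variable $t_n$ is at most $(4/\pi)|P_0|$, which completes the induction.
\end{proof}

For a positive definite symmetric matrix $G$ put
\[
D_G=\Bigl|\bigwedge_{j=1}^n\Bigl(d\varphi_j+\ii\sum_lG_{jl}\,dy_l\Bigr)\Bigr| .
\]
On a Lagrangian subspace, $(\det G)^{-1/2}D_G$ is the volume density of the metric
\[
g_G=\sum G_{jl}\,dy_jdy_l+\sum (G^{-1})_{jl}\,d\varphi_jd\varphi_l .
\]

\begin{lem}\label{lem:mono}
If $0<G'\leq G$, then $D_{G'}\leq D_G$ on every Lagrangian subspace $V$. If $G-G'$ is positive definite, then equality holds only when $dy=0$ on $V$.
\end{lem}

\begin{proof}
Choose $\epsilon\leq1$ with $G'\leq\epsilon G$, and with $\epsilon<1$ in the second case. Suppose first that $V$ is a graph $dy=H\,d\varphi$, where $H$ is symmetric. Then
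\[
D_G=|\det(I+\ii\,GH)|\,|d\varphi_1\wedge\dots\wedge d\varphi_n|,
\qquad
|\det(I+\ii\,GH)|^2=\prod_j(1+\sigma_j^2),
\]
where $\sigma_1\geq\dots\geq\sigma_n$ are the singular values of the symmetric matrix $B=G^{1/2}HG^{1/2}$. The corresponding matrix for $G'$ is $CB\,{}^tC$, where $C=G'^{1/2}G^{-1/2}$ satisfies $\|C\|^2\leq\epsilon$. Its $j$-th singular value is therefore at most $\epsilon\sigma_j$.

We have $\sigma_j=\tan\beta_j$, where the $\beta_j$ are the principal angles between $V$ and $\{dy=0\}$ with respect to $g_G$. Thus
\[
D_{G'}^2\ \leq\ D_G^2\prod_{j=1}^n(\cos^2\beta_j+\epsilon^2\sin^2\beta_j).
\]
Graphs are dense in the Lagrangian Grassmannian, so this inequality holds for every $V$. Both assertions follow.
\end{proof}

\subsection{The basic estimate}

Let $L\subset T^\ast T^n$ be exact. By Lemma \ref{lem:exactcurve}, $K_{s,\tau}=K_{F_\tau}$ for the function $F(\varphi)=\sum_jF_{s_j}(\varphi_j)$. By Proposition \ref{pro:crofton} and Fubini's theorem, this $F$ satisfies the assumption of Lemma \ref{lem:count} for almost every $s$. We integrate that lemma over $s$, and then apply Proposition \ref{pro:crofton} and Lemma \ref{lem:poly}. This gives
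\[
2^n\leq\int_{\mathcal P}\sum_{z\in L\cap K_{s,\tau}}e^{\langle b,y(z)\rangle}\,d\nu
\leq\frac{2^n}{(2\pi)^n}\int_{L\cap U}e^{\langle b,y\rangle}\,|\zeta_1\wedge\dots\wedge\zeta_n| .
\]
We have proved

\begin{thm}\label{thm:basic}
For all profiles $Y_1,\dots,Y_n$, every exact Lagrangian submanifold $L\subset T^\ast T^n$ and every $b\in\R^n$,
\[
\int_{L\cap U}e^{\langle b,y\rangle}\,|\zeta_1\wedge\dots\wedge\zeta_n|\ \geq\ (2\pi)^n .
\]
\end{thm}

Equality holds for the zero section. In each of the following cases it remains to choose the profiles so that a suitable constant multiple of this integrand lies below the volume density, with equality along the zero section.

\section{The case $M=\C^n$}
\label{sec:Cn}

Let $\Gamma=\Z_{k_1}\times\dots\times\Z_{k_n}$ with all $k_j\geq2$. The group of sign changes is the case $k_1=\dots=k_n=2$. Here $x_j=|z_j|^2/2$, and $T(R)=T_a$ with $a_j=R_j^2/2$. Put $p_j=|z_j|^2/R_j^2$. The coordinates \eqref{eq:quot} become
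\[
\varphi_j=k_j\theta_j,\qquad y_j=\frac{a_j}{k_j}(p_j-1).
\]

\subsection{Description of the volume density}

On a Lagrangian subspace the Euclidean volume density is $dv=|dz_1\wedge\dots\wedge dz_n|$. Since $dz_j/z_j=dp_j/(2p_j)+\ii\,d\varphi_j/k_j$, we have
\begin{equation}\label{eq:dv}
dv=\prod_{j=1}^n\frac{R_j\sqrt{p_j}}{k_j}\cdot
\Bigl|\bigwedge_{j=1}^n\Bigl(d\varphi_j+\ii\,\frac{k_j}2\,\frac{dp_j}{p_j}\Bigr)\Bigr| .
\end{equation}

\subsection{Choice of the profiles}

The function $pe^{1-p}$ increases from $0$ to $1$ on $(0,1]$ and decreases from $1$ to $0$ on $[1,\infty)$. Its only critical point is the nondegenerate maximum at $p=1$. Hence there is a unique increasing diffeomorphism $p:J\to(0,\infty)$ such that
\begin{equation}\label{eq:p}
\cos^2r=p\,e^{1-p},
\end{equation}
and it satisfies $p(r)=1+\sqrt2\,r+O(r^2)$. We take the profiles
\[
Y_j(r)=\frac{a_j}{k_j}\bigl(p(r)-1\bigr).
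\]
Then $U=(\C^\ast)^n/\Gamma$ and $p_j=p(r_j)$. With $p=p(r)$ and $p^\ast=p(-r)$, all these profiles have the weight
\[
w=\frac{2(1-p^\ast)}{p-p^\ast}.
\]
Logarithmic differentiation of \eqref{eq:p} gives $2\tan r\,dr=(p-1)\,dp/p$. Therefore
\begin{equation}\label{eq:kappa}
\zeta_j=\cos r_j\Bigl(d\varphi_j+\ii\,\kappa(r_j)\frac{dp_j}{p_j}\Bigr),
\qquad
\kappa(r)=\frac{w\,(p-1)}{2\sin r}.
\end{equation}

\begin{lem}\label{lem:kappa}
We have $0<\kappa(r)<1$ for all $r\in J$.
\end{lem}

\begin{proof}
By \eqref{eq:w} the function $\kappa$ is even, and $\kappa(0)=1/\sqrt2$. Let $r>0$, so that $p^\ast<1<p$. Then
\[
\frac1\kappa=\frac{\sin r}{p-1}+\frac{\sin r}{1-p^\ast}.
\]
For $t>0$ the inequality $e^{(t-1)/2}\geq(1+t)/2$ gives
\[
1-te^{1-t}\ \geq\ 1-\frac{4t}{(1+t)^2}=\Bigl(\frac{t-1}{t+1}\Bigr)^2 .
\]
The left hand side equals $\sin^2r$ both for $t=p$ and for $t=p^\ast$. Hence
\[
\frac1\kappa\ \geq\ \frac1{1+p}+\frac1{1+p^\ast}=1+\frac{1-pp^\ast}{(1+p)(1+p^\ast)} .
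\]
It remains to see that $pp^\ast<1$. Put $h(t)=t-\log t$. By \eqref{eq:p}, $h(p^\ast)=h(p)$. Since $p-1/p>2\log p$ for $p>1$, we have $h(p)>h(1/p)$. As $h$ is decreasing on $(0,1)$, it follows that $p^\ast<1/p$.
\end{proof}

\subsection{Volume estimate}

Let $L\subset(\C^\ast)^n$ be $\Gamma$-invariant and $a$-exact, and let $\bar L=L/\Gamma$. By Lemma \ref{lem:kappa} we have $\kappa(r_j)<k_j/2$. Since $dp_j/p_j$ is a positive multiple of $dy_j$, Lemma \ref{lem:mono} compares the wedge products coming from \eqref{eq:dv} and \eqref{eq:kappa}. By \eqref{eq:p}, $\sqrt{p_j}=e^{(p_j-1)/2}\cos r_j$. Thus on $\bar L$,
\begin{equation}\label{eq:compare}
dv\ \geq\ \prod_{j=1}^n\frac{R_j}{k_j}\,e^{(p_j-1)/2}\cdot|\zeta_1\wedge\dots\wedge\zeta_n| ,
\end{equation}
and the inequality is strict at every point where $dy$ does not vanish on the tangent space of $\bar L$.

Let $c\in\R^n$. Both $p_j-1$ and $|z_j|^2-R_j^2$ are constant multiples of $y_j$. So there is $b\in\R^n$ with
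\[
\sum_jc_j(|z_j|^2-R_j^2)+\frac12\sum_j(p_j-1)=\langle b,y\rangle .
\]
The covering $L\to\bar L$ has degree $k_1\cdots k_n$. By \eqref{eq:compare} and Theorem \ref{thm:basic},
\[
\int_Le^{\sum c_j(|z_j|^2-R_j^2)}\,dv
\ \geq\ \prod_jR_j\cdot\int_{\bar L}e^{\langle b,y\rangle}|\zeta_1\wedge\dots\wedge\zeta_n|
\ \geq\ \prod_j2\pi R_j .
\]
If equality holds, then \eqref{eq:compare} is an equality everywhere, so $y$ is constant on $\bar L$. A compact $n$-dimensional submanifold of a torus $\{y=\mathrm{const}\}$ is the whole torus, and exactness forces the constant to be $0$. Hence $L=T(R)$.

Finally, the hyperplane $\{z_j=0\}$ is fixed by $\Z_{k_j}$, so Lemma \ref{lem:equiv} applies to $\Gamma$. We conclude

\begin{thm}\label{thm:Cn}
Let $k_1,\dots,k_n\geq2$, and let $L\subset(\C^\ast)^n$ be a Lagrangian submanifold which is invariant under $\Gamma=\Z_{k_1}\times\dots\times\Z_{k_n}$ and on which $\sum(|z_j|^2-R_j^2)d\theta_j$ is exact. Then for every $c\in\R^n$,
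\[
\int_L\exp\Bigl(\sum_jc_j(|z_j|^2-R_j^2)\Bigr)\,dv\ \geq\ \Vol(T(R)),
\]
with equality only for $L=T(R)$. In particular, $T(R)$ is the unique volume minimizer among its images under Hamiltonian isotopies which commute with $\Gamma$.
\end{thm}

\begin{rem0}
(1) Let $L\subset(\C^\ast)^n$ be a $\Gamma$-invariant Lagrangian torus such that $\theta:L\to T^n$ has nonzero degree. The classes $[d\theta_j]$ form a basis of $H^1(L;\R)$, so the Liouville class of $L$ is $\sum A_j[d\theta_j]/2\pi$ for unique real numbers $A_j$. They are positive, because an exact Lagrangian submanifold meets the zero section by Proposition \ref{pro:spec}. The theorem then reads
\[
\Vol(L)^2\ \geq\ (4\pi)^nA_1\cdots A_n .
\]

(2) For $R_j^2=2$ and $c_j=-1/4$, the theorem says that the self-shrinking Clifford torus minimizes the Gaussian volume among its sign-symmetric Hamiltonian deformations. Among all Hamiltonian deformations, the Clifford torus in $\C^2$ is not even a local minimizer of the entropy (\cite{ELS}).

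(3) The symmetry is used in Lemma \ref{lem:equiv} and in the inequality $\kappa<k_j/2$. The latter fails for $k_j=1$, since $\kappa(0)=1/\sqrt2$. No other choice of profiles can repair this, because without symmetry the weighted inequality is false: a small translation of the self-shrinking torus decreases its Gaussian volume.
\end{rem0}

\section{The case $M=\C P^n$}
\label{sec:CPn}

We normalize the Fubini--Study metric so that the Hopf map $\varpi:S^{2n+1}(1)\to\C P^n$ is a Riemannian submersion. The Lagrangian orbits of the diagonal torus are the tori $\varpi(T(R))$, where $R=(R_0,\dots,R_n)$ and $\sum R_j^2=1$. The Clifford torus is the orbit with $R_0=\dots=R_n$.

On $S^{2n+1}(1)\cap(\C^\ast)^{n+1}$ the form
\[
\lambda_R=\frac12\sum_{j=0}^n(|z_j|^2-R_j^2)\,d\theta_j
\]
is invariant under the Hopf action and vanishes on its orbits. It therefore descends to the complement $M^\circ$ of the coordinate hyperplanes. There it is the form $\sum(x_j-a_j)d\theta_j$ of Section \ref{sec:exact} which belongs to the orbit $\varpi(T(R))$.

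Let $\Gamma=\Z_{k_0}\times\dots\times\Z_{k_n}$ with all $k_j\geq2$, and let $L\subset M^\circ$ be a $\Gamma$-invariant Lagrangian submanifold on which $\lambda_R$ is exact. Then $\hat L=\varpi^{-1}(L)$ is a compact connected Lagrangian submanifold of $(\C^\ast)^{n+1}$. It is $\Gamma$-invariant, and $\lambda_R$ is exact on it. All Hopf fibers have length $2\pi$, so Theorem \ref{thm:Cn} gives
\[
2\pi\,\Vol(L)=\Vol(\hat L)\ \geq\ \Vol(T(R))=2\pi\,\Vol\bigl(\varpi(T(R))\bigr),
\]
with equality only for $\hat L=T(R)$.

The factor $\Z_{k_j}$ acts nontrivially on $\C P^n$ and fixes the hyperplane $\{z_j=0\}$. Hence Lemma \ref{lem:equiv} applies to the image of $\Gamma$ in the diagonal torus. We conclude

\begin{thm}\label{thm:CPn}
Let $k_0,\dots,k_n\geq2$, and let $L\subset\C P^n$ be a Lagrangian submanifold which is disjoint from the coordinate hyperplanes and invariant under $\Gamma=\Z_{k_0}\times\dots\times\Z_{k_n}$. If $\lambda_R$ is exact on $L$, then
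\[
\Vol(L)\ \geq\ (2\pi)^nR_0\cdots R_n,
\]
with equality only for $L=\varpi(T(R))$. In particular, every Lagrangian orbit of the diagonal torus, including the Clifford torus, is the unique volume minimizer among its images under Hamiltonian isotopies which commute with $\Gamma$.
\end{thm}

\section{The case of compact toric K\"ahler manifolds}
\label{sec:toric}

Let $M$ be a compact toric K\"ahler manifold and $T$ a Lagrangian orbit. We normalize the action coordinates so that $T=\{x=0\}$. The angle coordinates can be chosen so that the metric on $M^\circ$ is
\[
\sum G_{jl}(x)\,dx_jdx_l+\sum(G(x)^{-1})_{jl}\,d\theta_jd\theta_l
\]
with $G(x)$ positive definite (\cite{Abr}). In this section $D_G$ is formed with $(\theta,x)$ in place of $(\varphi,y)$. Put $v=(\det G)^{-1/2}$. Then the volume density on a Lagrangian subspace is $v(x)D_{G(x)}$, and $\Vol(T)=(2\pi)^nv(0)$.

\subsection{Choice of the profiles}

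Let $b=\nabla\log v(0)$. By Taylor's formula we can fix $\epsilon>0$ so small that the box $Q=\{|x_j|\leq\pi\epsilon/2\ (j=1,\dots,n)\}$ lies in the interior of the moment polytope and
\begin{equation}\label{eq:taylor}
v(x)\ \geq\ v(0)\exp\Bigl(\langle b,x\rangle-\frac{|x|^2}{4\epsilon^2}\Bigr)\qquad(x\in Q).
\end{equation}
Next fix $k_0\geq2$ so large that $G-\frac{2}{k_0\epsilon}I$ is positive definite on $Q$.

Let $k\geq k_0$ and $\Gamma=(\Z_k)^n$, so that $\varphi=k\theta$ and $y=x/k$. We take the profiles $Y_j(r)=\epsilon r/k$. Then $w=1$ and $x_j=\epsilon r_j$, and $U$ lies over the interior of $Q$. With $\delta=1/(k\epsilon)$,
\[
\zeta_j=k\,(\cos r_j\,d\theta_j+\ii\,\delta\,dx_j).
\]

\subsection{Volume estimate}

For positive numbers $m_j$ we have
\[
\Bigl|\bigwedge_j(m_j\,d\theta_j+\ii\,\delta\,dx_j)\Bigr|
=\delta^n\Bigl|\bigwedge_j\Bigl(dx_j+\ii\,\frac{m_j}\delta\,d\theta_j\Bigr)\Bigr| .
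\]
Exchanging $x$ and $\theta$ does not change the Lagrangian subspaces. So Lemma \ref{lem:mono} shows that on such subspaces this density is nondecreasing in each $m_j$.

Take $m_j=\max(\cos r_j,1/2)$. Then $m_j\leq e^{-r_j^2/4}$, because $\cos r\leq e^{-r^2/2}$ on $J$ and $1/2<e^{-\pi^2/16}$. Moreover $\delta/m_j\leq2/(k_0\epsilon)$. Using Lemma \ref{lem:mono} once more, we get
\[
k^{-n}|\zeta_1\wedge\dots\wedge\zeta_n|\ \leq\ m_1\cdots m_n\,D_{\diag(\delta/m_j)}\ \leq\ e^{-|x|^2/4\epsilon^2}D_G ,
\]
and the second inequality is strict unless $dx=0$ on the subspace. Together with \eqref{eq:taylor} this gives
\[
v\,D_G\ \geq\ k^{-n}v(0)\,e^{\langle kb,y\rangle}\,|\zeta_1\wedge\dots\wedge\zeta_n| .
\]

Let $L\subset M^\circ$ be $\Gamma$-invariant and $0$-exact. We integrate the last inequality over $\bar L\cap U$ and apply Theorem \ref{thm:basic}. Since $L\to\bar L$ has degree $k^n$, we obtain $\Vol(L)\geq(2\pi)^nv(0)$. If equality holds, then $\bar L\setminus U$ has measure zero and $dx=0$ on $\bar L\cap U$. Hence $x$ is constant on $L$, and $L=T$ as before.

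Every point of $M\setminus M^\circ$ is fixed by a circle subgroup of $T^n$, and such a subgroup contains a nontrivial element of $\Gamma$. Thus Lemma \ref{lem:equiv} applies, and we conclude

\begin{thm}\label{thm:toric}
Let $T$ be a Lagrangian orbit of a compact toric K\"ahler manifold. There is an integer $k_0$ such that, for every $k\geq k_0$, the torus $T$ is the unique volume minimizer among its images under Hamiltonian isotopies which commute with $(\Z_k)^n$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{Ab} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012), 251--313.

\bibitem{Abr} M.~Abreu, \emph{K\"ahler geometry of toric manifolds in symplectic coordinates}, Fields Inst. Commun. 35, Amer. Math. Soc., 2003, 1--24.

\bibitem{An} H.~Anciaux, \emph{An isoperimetric inequality for Hamiltonian stationary Lagrangian tori in $\C^2$ related to Oh's conjecture}, Math. Z. 241 (2002), 639--664.

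\bibitem{Be} A.~L.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{dB} N.~G.~de Bruijn, \emph{Inequalities concerning polynomials in the complex domain}, Nederl. Akad. Wetensch. Proc. 50 (1947), 1265--1272.

\bibitem{Ch} Yu.~V.~Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. 223 (1996), 547--559.

\bibitem{ELS} C.~G.~Evans, J.~D.~Lotay and F.~Schulze, \emph{Remarks on the self-shrinking Clifford torus}, J. Reine Angew. Math. 765 (2020), 139--170.

\bibitem{FSS} K.~Fukaya, P.~Seidel and I.~Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008), 1--27.

\bibitem{Go} E.~Goldstein, \emph{Some estimates related to Oh's conjecture for the Clifford tori in $\C P^n$}, preprint, 2003.

\bibitem{IO} H.~Iriyeh and H.~Ono, \emph{Almost all Lagrangian torus orbits in $\C P^n$ are not Hamiltonian volume minimizing}, Ann. Global Anal. Geom. 50 (2016), 85--96.

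\bibitem{IOS} H.~Iriyeh, H.~Ono and T.~Sakai, \emph{Integral geometry and Hamiltonian volume minimizing property of a totally geodesic Lagrangian torus in $S^2\times S^2$}, Proc. Japan Acad. Ser. A 79 (2003), 167--170.

\bibitem{IST} H.~Iriyeh, T.~Sakai and H.~Tasaki, \emph{Lagrangian Floer homology of a pair of real forms in Hermitian symmetric spaces of compact type}, J. Math. Soc. Japan 65 (2013), 1135--1151.

\bibitem{Kr} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. 17 (2013), 639--731.

\bibitem{LY} J.~Lee and E.~Yeon, \emph{The Lagrangian Willmore conjecture in $\C^2$}, arXiv:2611.39701.

\bibitem{LMY} Y.~Luo, H.~Ma and J.~Yin, \emph{Uniqueness of embedded minimal Lagrangian tori in $\C P^2$}, arXiv:2609.18749.

\bibitem{MO} H.~Ma and Y.~Ohnita, \emph{Hamiltonian stability of the Gauss images of homogeneous isoparametric hypersurfaces}, arXiv:1207.0338.

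\bibitem{Oh90} Y.-G.~Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. 101 (1990), 501--519.

\bibitem{Oh93} Y.-G.~Oh, \emph{Volume minimization of Lagrangian submanifolds under Hamiltonian deformations}, Math. Z. 212 (1993), 175--192.

\bibitem{Oh97}Y.-G.~Oh, \emph{Symplectic topology as the geometry of action functional. I}, J. Differential Geom. 46 (1997), 499--577.

\bibitem{Ono} H.~Ono, \emph{Hamiltonian stability of Lagrangian tori in toric K\"ahler manifolds}, Ann. Global Anal. Geom. 31 (2007), 329--343.

\bibitem{Si} J.-C.~Sikorav, \emph{Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne}, Comment. Math. Helv. 62 (1987), 62--73.

\bibitem{Vi92} C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992), 685--710.

\bibitem{Vi00} C.~Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000), 411--431.

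\end{thebibliography}

\end{document}
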